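\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\YY}{\mathcal{Y}}

\title[Garside structures from coarse lattices]{Garside structures from coarse lattices and applications to hyperbolic and Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{center}
\begin{minipage}{0.8\textwidth}
\textsc{Abstract.}
Haettel and Huang gave a sufficient condition for a product $G\times\Z$ to be a Garside group. For acylindrically hyperbolic $G$ we give a necessary and sufficient condition. It asks for the lattice property only up to bounded error, and it covers all central extensions of $G$ by $\Z$. In particular, a weak Garside group with acylindrically hyperbolic central quotient is a Garside group.

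We deduce that $G\times\Z$ is Garside for every torsion-free hyperbolic group $G$ and for the Artin groups of types $\widetilde B_n$ and $\widetilde C_n$. We also deduce that pure braid groups and all complex braid groups are Garside.
\end{minipage}
\end{center}

\section{Introduction}

Garside groups were introduced by Dehornoy and Paris \cite{DP99} to capture the combinatorics of braid groups. Such a group acts simply transitively on a lattice, subject to some finiteness conditions. If the action is only free with finitely many orbits, one gets the \emph{weak Garside groups} of Bessis \cite{Bes06}, which are the vertex groups of Garside groupoids. Several classical groups come with a natural structure of this weaker kind, among them the groups of simplicial arrangements \cite{Del72}, the pure braid groups \cite{Kra08} and the complex braid group $B(G_{31})$ \cite{Bes15}. All structures in this article have finitely many simple elements.

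Haettel and Huang \cite[Theorem~3.9]{HH25} proved that $G\times\Z$ is Garside if $G$ is presented by a finite set with a partial multiplication satisfying four conditions on meets and joins. They checked these conditions for surface groups, for certain $T(5)$ and systolic presentations, and for Artin groups assembled from pieces of cyclic and spherical type. The conditions must hold exactly, in a complex with a single vertex, so each application requires a special presentation.

\subsection{New Garside groups}
For acylindrically hyperbolic groups we remove both constraints. A \emph{coarse lattice} is a poset on which the group acts freely with finitely many orbits, and in which joins are only required to exist approximately (Definition~\ref{def:coarse}).

\begin{mthm}[=Theorem~\ref{thm:main}]\label{A}
Let $H$ be a torsion-free group and let $z\neq e$ be a central element such that $H/\<z\>$ is acylindrically hyperbolic. The following are equivalent.
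\begin{enumerate}
\item $H$ is a Garside group, with Garside element $z$.
\item $H$ is a weak Garside group.
\item There is a coarse lattice for $(H,z)$.
\end{enumerate}
\end{mthm}

The setting of \cite{HH25} is $H=G\times\Z$ and $z=(e,1)$. Without acylindrical hyperbolicity we still prove that (3) implies (2), but we make no claim about (1). Condition (3) can be checked by large-scale geometry, which gives the following.

\begin{mthm}[=Theorem~\ref{thm:hyp}]\label{B}
For a hyperbolic group $G$, the product $G\times\Z$ is Garside if and only if $G$ is torsion-free. Moreover, every torsion-free central extension of a non-elementary hyperbolic group by $\Z$ is Garside.
\end{mthm}

Thus the result of \cite{HH25} on hyperbolic surfaces extends to closed negatively curved manifolds of any dimension. Applied to the group announced in \cite{Ope26}, Theorem~\ref{B} yields a Garside group which is not residually finite. Nothing else here depends on that preprint.

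\subsection{Applications to Artin groups and complex braid groups}
The problem of determining the Artin groups whose product with $\Z$ is Garside is recorded as open in \cite{CG26}. Of the four infinite Euclidean families, \cite{HH25} covers $\widetilde A_n$. We add two more, together with all finite index subgroups.

\begin{mthm}[=Theorem~\ref{thm:artin}]\label{C}\
\begin{enumerate}
\item If $G$ has finite index in an Artin group of type $\widetilde A_n$, $\widetilde B_n$ or $\widetilde C_n$, then $G\times\Z$ is Garside.
\item Every finite index subgroup of an irreducible spherical Artin group is Garside. In particular, pure braid groups are Garside.
\end{enumerate}
\end{mthm}

We do not treat the other Euclidean types, and the general problem remains open.

Braid groups of well-generated complex reflection groups are Garside \cite{Bes15}. For the groups $B(de,e,n)$, the structures of \cite{CLL15} have infinitely many simple elements. For $B(G_{31})$ only a groupoid structure was known, see \cite{Gar24}.

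\begin{mthm}[=Theorem~\ref{thm:complex}]\label{D}
The braid group of every finite complex reflection group is Garside.
\end{mthm}

\subsection{Structure of the article}
Section~\ref{sec:back} contains background. In Section~\ref{sec:coarse} we show that the Dedekind--MacNeille completion of a coarse lattice has finitely many orbits. This is an ordered analogue of the work of Lang \cite{Lan13} and of Chalopin, Chepoi, Genevois, Hirai and Osajda \cite{CCG} on injective and Helly hulls.

Sections~\ref{sec:one} and \ref{sec:seed} reduce the number of orbits to one. We identify all vertices of the quotient complex and kill the resulting loops with triangles. The triangles are subject to a girth condition in the link, as in \cite{BM00,HH25}. Three loops whose ends are far apart in the link provide enough room for this, however many vertices there are. To produce these loops we shorten the distance along a small cancellation family of geodesics, in the spirit of the counting functions of Epstein and Fujiwara \cite{EF97}, and then take the completion. Sections~\ref{sec:hyp} and \ref{sec:artin} contain the applications.

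\section{Background}\label{sec:back}

\subsection{Garside groups and germs}
A group $H$ is \emph{Garside}, with \emph{Garside element} $\Delta$, if it is generated by a submonoid $H^+\ni\Delta$ with the following properties. The prefix and suffix orders of $H^+$ are lattices. The factorizations of any given element of $H^+$ into nontrivial factors have bounded length. The prefixes and the suffixes of $\Delta$ form the same finite set, which generates $H^+$. Positive powers of Garside elements are Garside elements, and direct products of Garside groups are Garside.

\begin{defi}
A \emph{central germ} is a finite set $E$ with a partial multiplication and elements $e\neq\Delta$ such that:
\begin{itemize}
\item $e$ is a unit, both cancellation laws hold, and $u\cdot v=e$ forces $u=v=e$;
\item $(u\cdot v)\cdot w$ is defined if and only if $u\cdot(v\cdot w)$ is, and then they are equal;
\item for each $u$ there is $\bar u$ with $u\cdot\bar u=\bar u\cdot u=\Delta$;
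\item the prefix order, given by $u\leq u\cdot v$, is a lattice.
\end{itemize}
The group $G_E$ is generated by $E$, with a relation $uv=w$ whenever $u\cdot v=w$. An \emph{atom} is a minimal element of $E\setminus\{e\}$. The \emph{link} $\Lk(E)$ is the graph on $E\setminus\{e,\Delta\}$ whose edges join distinct comparable elements.
\end{defi}

Labeling the interval $[u,u\cdot v]$ by $v$ makes $E$ a finite combinatorial Garside structure. So \cite[Theorem~1.17]{McC05}, see also \cite[Theorem~2.9]{HH25}, gives the following.

\begin{thm}\label{thm:germ}
If $E$ is a central germ, then $G_E$ is a Garside group with central Garside element $\Delta$.
\end{thm}

Recall that a finite bounded poset is a lattice if and only if, whenever $p,q<r,s$ are four distinct elements, some $x$ satisfies $p,q\leq x\leq r,s$ \cite[Proposition~2.4]{HH25}.

\subsection{Posets with a central translation}\label{sub:posets}
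Let $z$ be a central element of infinite order in a group $H$, and put $G=H/\<z\>$. When $H$ acts on a set, we write $x+k$ for $z^kx$.

\begin{defi}
An \emph{$(H,z)$-poset} is a nonempty poset $P$ with finite intervals, on which $H$ acts freely by automorphisms with finitely many orbits, such that for all $x,y\in P$ we have $x<x+1$, and $x\leq y+k$ for some $k$. It is a \emph{Garside lattice} if it is a lattice. The group $H$ is \emph{weak Garside} if it has a Garside lattice for some $z$.
\end{defi}

This includes the weak Garside groups of finite type of \cite{Bes06,HH24}. Indeed, in a connected Garside groupoid, the morphisms with a given source form a lattice. The vertex group acts freely on it, and some power of $\Delta$ is a central element of that group. Finite index subgroups of weak Garside groups are weak Garside. Weak Garside groups are torsion-free, since a finite subgroup fixes the meet of any of its orbits.

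For an $(H,z)$-poset $P$, put $X=P/\<z\>$ and
\begin{gather*}
d(x,y)=\min\{k\in\Z : x\leq y+k\},\qquad \rho(x,y)=d(x,y)+d(y,x),\\
\<x,o,y\>=d(x,o)+d(o,y)-d(x,y).
\end{gather*}
The function $d$ satisfies the triangle inequality, and $d(x+i,y+j)=d(x,y)+i-j$. So $\rho$ and $\<\cdot,\cdot,\cdot\>$ are nonnegative and descend to $X$. We often use the same letter for a point of $P$ and for its image in $X$.

The function $\rho$ is a $G$-invariant metric on $X$. The ball of radius $k$ about $o$ is the image of $[o,o+k]$, so it is finite. The quantity $\<x,o,y\>$ is $1$-Lipschitz in each variable, hence at most $\rho(o,x)$ and at most $\rho(o,y)$. We say that $m$ is \emph{between $x$ and $y$} if $\<x,m,y\>=0$; the order of $x$ and $y$ matters. Expanding the definitions gives
\begin{gather}
\<x,o,y\>+\<y,o,x\>=\rho(x,o)+\rho(o,y)-\rho(x,y),\label{eq:sym}\\
\<x,m,y\>=\<x,o,y\>-\rho(o,m)+\<x,m,o\>+\<o,m,y\>.\label{eq:move}
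\end{gather}

\subsection{Acylindrical hyperbolicity}\label{sub:ah}
A group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a hyperbolic space. Such a group has finite center, and its finite index subgroups are again acylindrically hyperbolic \cite{Osi16}.

A subgroup $F$ of a finitely generated group is \emph{Morse} if every quasi-geodesic with endpoints in $F$ stays within a distance of $F$ that depends only on the quasi-geodesic constants. A geodesic line is \emph{strongly contracting} if the balls disjoint from it have nearest point projections of uniformly bounded diameter. We use the following facts.

\begin{itemize}
\item[(AH1)] A finitely generated acylindrically hyperbolic group $G$ has a maximal finite normal subgroup $K$, and $G/K$ contains a malnormal Morse free subgroup $F$ of rank two. Indeed, $G$ has a hyperbolically embedded subgroup $F\times K$ \cite[Theorem~2.24]{DGO17}. This subgroup is almost malnormal \cite[Proposition~4.33]{DGO17} and Morse \cite[Theorem~2]{Sis16}.
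\item[(AH2)] Suppose that a group acts properly on a connected graph, and that some element translates a strongly contracting line. Then the group is virtually cyclic or acylindrically hyperbolic (\cite[Theorem~H]{BBF15} and \cite[Theorem~1.2]{Osi16}).
\end{itemize}

\section{Coarse lattices}\label{sec:coarse}

\begin{defi}\label{def:coarse}
An $(H,z)$-poset $P$ is a \emph{coarse lattice} if there is an integer $R\geq1$ such that the following hold for every $o\in P$.
\begin{itemize}
\item[(CL1)] If $\<x,o,y\>>0$, then there is $m$ with $\rho(o,m)\leq R$ and $\<x,m,y\><\<x,o,y\>$.
\item[(CL2)] If $A,B\subset P$ are nonempty and $\<a,o,b\>\geq R$ for all $(a,b)\in A\times B$, then there is $m$ with $\rho(o,m)\leq R$ and $\<a,m,b\><\<a,o,b\>$ for all $(a,b)\in A\times B$.
\end{itemize}
\end{defi}

\subsection{Medians in a Garside lattice}
Let $L$ be a Garside lattice, $o\in L$ and $k\geq0$. For $x\in X$ with $\rho(o,x)\geq k$, let $x'$ and $x''$ be the lifts of $x$ with $d(x',o)=k$ and $d(o,x'')=0$. Put
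\[x_k=o\vee x',\qquad x^k=(o+k)\wedge x''.\]

\begin{lem}\label{lem:median}\
\begin{enumerate}
\item The points $x_k$ and $x^k$ are at distance $k$ from $o$ and at distance $\rho(o,x)-k$ from $x$. In particular, $\rho$ is the path metric of a locally finite graph with vertex set $X$.
\item If $\<x,o,y\>\geq k$, then $x_k$ and $y^k$ are joined by a path of length at most $k$ in the sphere of radius $k$ about $o$.
\item Let $A,B$ be nonempty, with $\<a,o,b\>\geq k$ on $A\times B$. Then there is $m$ with $\rho(o,m)=k$ such that, on $A\times B$,
\[\<a,m,o\>=\<o,m,b\>=0,\qquad \<a,m,b\>=\<a,o,b\>-k.\]
In particular, $L$ is a coarse lattice with $R=1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $j=\rho(o,x)-k$. Both points lie in $[o,o+k]$. Moreover $x_k\in[x',x'+j]$ and $x^k\in[x''-j,x'']$. This bounds the distances from above, and the triangle inequality forces equality.

(2) The hypothesis says that $x'\leq y''$. Since also $x'\leq o+k$ and $o\leq y''$, we get $x_k\leq y^k$. Any $m\in[x_k,y^k]$ satisfies
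\[d(x',m)\leq0,\quad d(m,o)\leq k,\quad d(o,m)\leq0,\quad d(m,y'')\leq0.\]
As $d(x',o)=k$ and $d(o,y'')=0$, all four are equalities. So $\rho(o,m)=k$ and $\<x,m,o\>=\<o,m,y\>=0$. The points $(x_k+i)\wedge y^k$, for $0\leq i\leq k$, form the required path.

(3) Let $m$ be the join of the elements $a_k$, $a\in A$, in the finite lattice $[o,o+k]$. It lies in every $[a_k,b^k]$. Apply the previous paragraph and \eqref{eq:move}.
\end{proof}

\subsection{The completion}
A \emph{cut} of $P$ is a pair $(A,B)$ of nonempty subsets, where $A$ is the set of lower bounds of $B$ and $B$ is the set of upper bounds of $A$. Any two elements of $P$ have an upper and a lower bound. Hence the cuts, ordered by inclusion of $A$, form a lattice $\widehat P$ containing $P$ as a subposet. Each cut is the join of $A$ and the meet of $B$.

\begin{thm}\label{thm:completion}
If $H$ is torsion-free and $P$ is a coarse lattice for $(H,z)$, then $\widehat P$ is a Garside lattice for $(H,z)$.
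\end{thm}

\begin{proof}
Every $\xi\in\widehat P$ satisfies $\xi\leq\xi+1$, and lies in some $[a,a+k]$ with $a\in P$. If $h\xi=\xi$, then $ha\in[a-k,a+k]$. So the stabilizer of $\xi$ is finite, hence trivial. It remains to prove the two finiteness conditions.

\emph{Intervals are finite.} It suffices to consider $[o,o+k]$ with $o\in P$. An element $\xi$ of this interval is determined by its upper bounds in $P$. These form the intersection of $\{y\in P: y\geq o\}$ with the sets
\[U_x=\{y\in P: y\geq o,\ y\geq x\},\qquad x\in P,\quad x\leq\xi,\quad x\not\leq o.\]
Here $1\leq d(x,o)\leq k$. We show that there are finitely many such sets $U_x$.

If $y\in U_x$, then $d(x,o)+d(o,y)\leq k$ and $d(x,y)\leq0$. Applying (CL1) at most $k$ times, we find $m\in P$ with $\rho(o,m)\leq kR$ and $d(x,m)+d(m,y)\leq0$. We may translate $m$ into $[o,o+kR]$. Conversely, the existence of such an $m$ implies $x\leq y$. So $U_x$ is determined by the restriction of $d(x,\cdot)$ to the finite interval $[o,o+kR]$ of $P$. This restriction has values in $[1-kR,k]$, which leaves finitely many possibilities.

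\emph{There are finitely many orbits.} Let $\xi=(A,B)$. For $o\in P$ put $\alpha(o)=\max_{a\in A}d(a,o)$ and $\beta(o)=\max_{b\in B}d(o,b)$. Then $o-\beta(o)\leq\xi\leq o+\alpha(o)$, so $\alpha+\beta\geq0$. Choose $o$ minimizing $\alpha+\beta$. It suffices to show that $\alpha(o)+\beta(o)<3R$.

Suppose not. Let $A'=\{a\in A: d(a,o)\geq\alpha(o)-R\}$ and $B'=\{b\in B: d(o,b)\geq\beta(o)-R\}$. As $d(a,b)\leq0$, condition (CL2) applies to $A',B'$ and gives a point $m$. We have $d(a,m)+d(m,b)<\alpha(o)+\beta(o)$ on $A'\times B'$ by the choice of $m$. The same holds on the rest of $A\times B$, because $\rho(o,m)\leq R$. This contradicts the choice of $o$.
\end{proof}

\subsection{Recognizing coarse lattices}

\begin{lem}\label{lem:transfer}
Let $P$ be an $(H,z)$-poset, and let $\rho_0$ be another $G$-invariant metric on $X$ with finite balls. Suppose that there are subsets $I(x,y)\subset X$, for $x,y\in X$, and a constant $D$ such that:
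\begin{enumerate}
\item each point of $I(x,y)$ is within $\rho$-distance $D$ of a point between $x$ and $y$;
\item $I(x,o)\cap I(o,y)\cap I(x,y)\neq\emptyset$ for all $x,o,y$;
\item if $A,B$ are nonempty, $k\geq 1$ is an integer and $\rho_0(o,I(a,b))\geq k$ on $A\times B$, then some $m$ with $\rho_0(o,m)=k$ lies in all the sets $I(a,o)$ and $I(o,b)$.
\end{enumerate}
Then $P$ is a coarse lattice.
\end{lem}

\begin{proof}
By (1), $\<x,m,y\>\leq D$ for $m\in I(x,y)$. So \eqref{eq:move} gives
\begin{equation}\label{eq:descent}
\<x,m,y\>\leq\<x,o,y\>-\rho(o,m)+2D\qquad\text{for }m\in I(x,o)\cap I(o,y).
\end{equation}
Both metrics have finite balls and $G$ has finitely many orbits. So we can choose $k$ such that $\rho_0\geq k$ implies $\rho>2D$, and then $N$ such that $\rho_0\leq k$ implies $\rho\leq N$.

Suppose that $\<a,o,b\>>N+D$ on $A\times B$. Then $\rho(o,I(a,b))>N$, so $\rho_0(o,I(a,b))>k$. The point $m$ given by (3) satisfies $2D<\rho(o,m)\leq N$. By \eqref{eq:descent}, $\<a,m,b\><\<a,o,b\>$ on $A\times B$. This proves (CL2), and also (CL1) when $\<x,o,y\>>N+D$.

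If $\<x,o,y\>\leq N+D$, take $m$ as in (2). Then $\rho(o,m)\leq N+3D$ by \eqref{eq:descent}. By (1), some point between $x$ and $y$ is within $N+4D$ of $o$. So any integer $R>N+4D$ works.
\end{proof}

\section{From finitely many orbits to one orbit}\label{sec:one}

For a point $o$ of a Garside lattice, let $\Lk(o)$ be the graph on $\{x: o<x<o+1\}$ whose edges join distinct comparable elements.

\begin{defi}
A \emph{seed} in a Garside lattice consists of a point $o$ and elements $h_1,h_2,h_3\in H$ such that:
\begin{itemize}
\item each $h_io$ covers $o$ and belongs to $\Lk(o)$;
\item the six points $h_io$ and $h_i^{-1}o+1$ are pairwise at distance at least $4$ in $\Lk(o)$.
\end{itemize}
\end{defi}

The goal of this section is the following.

\begin{pro}\label{pro:one}
If a Garside lattice for $(H,z)$ has a seed, then $H$ is a Garside group with Garside element $z$.
\end{pro}

\subsection{Attaching triangles}
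Let $E$ be a central germ. Let $\mathcal A\subset E\setminus\{\Delta\}$ be a set of atoms such that $\bar a\notin\mathcal A$ for all $a\in\mathcal A$. Let $\mathcal T$ be a finite family of triples of elements of $\mathcal A$. For each $(a,b,c)\in\mathcal T$, add to $\Lk(E)$ three new edges $\{\bar a,b\}$, $\{\bar b,c\}$ and $\{\bar c,a\}$. A double edge counts as a cycle of length $2$.

\begin{lem}\label{lem:triangles}
Assume that no new edge lies on an embedded cycle of length at most $4$. Then adding the products
\[a\cdot b=\bar c,\qquad b\cdot c=\bar a,\qquad c\cdot a=\bar b\]
for all $(a,b,c)\in\mathcal T$ defines a central germ. Its group is the quotient of $G_E$ by the relations $abc=\Delta$.
\end{lem}

\begin{proof}
We use the cyclic symmetry of the triples. In $E$, associativity shows that $u\cdot v=\bar w$ implies $v\cdot w=\bar u$. The new products obey the same rule.

If a new product $a\cdot b=\bar c$ were defined a second time, the edge $\{\bar a,b\}$ would be double. If $a\cdot b'=\bar c$ with $b'\neq b$, the edge $\{\bar c,a\}$ would be double. If $a'\cdot b=\bar c$, then $\overline{a'}=b\cdot c=\bar a$. So the multiplication is well defined and cancellative.

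Suppose that $(u\cdot v)\cdot w$ is defined, with $u,v,w\neq e$. Then $u\cdot v\notin\mathcal A$, so the outer product is an old one. If the inner product is also old, associativity in $E$ applies. Otherwise $(u,v)=(a,b)$ for a triple $(a,b,c)$, and $\bar c\cdot w$ is defined in $E$. Then $w\leq c$, so $w=c$ and $u\cdot(v\cdot w)=a\cdot\bar a=\Delta=(u\cdot v)\cdot w$. The converse implication is symmetric.

The new comparabilities are exactly the new edges. Four distinct elements $p,q<r,s$ other than $e,\Delta$ form a $4$-cycle. This cycle consists of old edges, so some $x$ satisfies $p,q\leq x\leq r,s$ already in $E$. Hence the new order is a lattice. The last assertion holds because $\Delta$ is central in $G_E$.
\end{proof}

\subsection{Identifying the orbits}
Let $L$ be a Garside lattice with $n$ orbits, and let $o\in L$. For $x<y<x+1$, let $s(x,y)$ be the $H$-orbit of the pair $(x,y)$. Put $s(x,x)=e$ and $s(x,x+1)=\Delta$ for all $x$. Let $E$ be the set of these symbols, with the products
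\[s(x,y)\cdot s(y,w)=s(x,w)\qquad\text{for }x\leq y\leq w\leq x+1.\]
As the action is free, a symbol has at most one representative with a given first entry, and at most one with a given second entry. So the product is well defined and cancellative. Either bracketing of a triple product is defined exactly when the factors are the steps of a chain $x\leq y\leq y'\leq y''\leq x+1$. We have $\overline{s(x,y)}=s(y,x+1)$.

The poset $E$ is obtained from the lattices $[x,x+1]$, one for each orbit, by identifying their minima and identifying their maxima. Thus $E$ is a central germ, and $\Lk(E)$ is the disjoint union of the corresponding graphs $\Lk(x)$.

The Hasse diagram of $L$ is connected. Choose a subtree whose vertices $x_0=o,x_1,\dots,x_{n-1}$ represent the orbits. By Lemma~\ref{lem:median}(1), $x<y$ implies $x<(x+1)\wedge y$. So if $y$ covers $x$, then $y\leq x+1$. The edges of the tree therefore define atoms $f_1,\dots,f_{n-1}$ of $E$.

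\begin{lem}\label{lem:group}
The group $G_E$ is obtained from $H$ by adding generators $f_1,\dots,f_{n-1}$, subject only to commuting with $z$. Under this identification $\Delta=z$, and $s(o,ho)=h$ whenever $o\leq ho\leq o+1$.
\end{lem}

\begin{proof}
For $x\leq y$, let $\sigma(x,y)\in G_E$ be the product of the symbols along a maximal chain from $x$ to $y$. We check by induction on the size of $[x,y]$ that the chain does not matter. Suppose that two chains begin with covers $x'$ and $x''$ of $x$. Then $w=x'\vee x''\leq y\wedge(x+1)$. By induction we may assume that both chains pass through $w$ and agree afterwards. Both products from $x$ to $w$ equal $s(x,w)$, as required.

For arbitrary $x,y$, put $\sigma(x,y)=\sigma(x,w)\sigma(y,w)^{-1}$, where $w\geq x,y$. This does not depend on $w$. It is $H$-invariant, and $\sigma(x,y)\sigma(y,y')=\sigma(x,y')$.

Let $H'$ be the group described in the statement. The assignments $h\mapsto\sigma(o,ho)$ and $f_j\mapsto f_j$ define a homomorphism $H'\to G_E$. Let $\theta_i$ be the word in the $f_j^{\pm1}$ read along the tree from $o$ to $x_i$, and put $\psi(hx_i)=h\theta_i\in H'$. Then $s(x,y)\mapsto\psi(x)^{-1}\psi(y)$ defines a homomorphism $G_E\to H'$. The two homomorphisms exchange $\psi(x)$ and $\sigma(o,x)$ for each $x\in L$. These elements generate the two groups, so the homomorphisms are mutually inverse.
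\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:one}]
Put $c_i=s(o,h_io)$ for $i=1,2,3$, so that $\bar c_i=s(o,h_i^{-1}o+1)$. For $4\leq i\leq20n$, add to $E$ two new elements $c_i$ and $\bar c_i$, whose only nontrivial products are $c_i\cdot\bar c_i=\bar c_i\cdot c_i=\Delta$. The result is a central germ. Its link has gained isolated vertices, and its group has gained generators $c_i$ subject only to commuting with $z$.

The elements $c_i,\bar c_i,f_j,\bar f_j$ are all distinct, since the $f_j$ join distinct pairs of distinct orbits. Let $\mathcal A$ consist of the $c_i$ and the $f_j$. Consider the triples
\[\text{(I)}\ \ (c_{i-3},c_{i-1},c_i),\ \ 4\leq i\leq20n;\qquad\text{(II)}\ \ (f_j,c_{20j},c_{20j+10}),\ \ 1\leq j<n.\]
The relations of type (I) successively eliminate $c_4,\dots,c_{20n}$. Those of type (II) then eliminate the $f_j$. The commutation relations with $z$ become redundant. By Lemma~\ref{lem:group}, the resulting group is $H$, with $\Delta=z$. By Theorem~\ref{thm:germ}, it remains to check the hypothesis of Lemma~\ref{lem:triangles}.

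Give $c_i$ and $\bar c_i$ the index $i$, and give all other vertices the index $0$. Old edges and edges of type (I) change the index by at most $3$. The edges of type (II) are pairwise disjoint. Their pairs of indices are $\{0,20j\}$, $\{20j,20j+10\}$ and $\{20j+10,0\}$, and these pairs are all different.

Consider an embedded cycle of length at most $4$. It cannot contain exactly one edge of type (II), because the other edges change the index by at most $9$ in total. If it contained two, they would be opposite sides of a $4$-cycle and would have the same pair of indices. So it contains none.

If the cycle contained both old edges and edges of type (I), then at most three old edges would join two of the six vertices of the seed. This is excluded by the definition of a seed.

Finally, an edge of type (I) joins $\bar c_p$ to $c_q$ with $q-p\in\{1,2,-3\}$, and no such edge is repeated. A $4$-cycle $\bar c_p,c_q,\bar c_r,c_s$ would give $(q-p)+(s-r)=(q-r)+(s-p)$, where $q-p$ differs from both terms on the right. This is impossible, since the six sums of two elements of $\{1,2,-3\}$ are distinct.
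\end{proof}

\section{Construction of a seed}\label{sec:seed}

The main goal of this section is the following.

\begin{pro}\label{pro:seed}
Assume that $(H,z)$ has a Garside lattice, and that $G=H/\<z\>$ contains a malnormal Morse free subgroup $F$ of rank two. Then $(H,z)$ has a Garside lattice with a seed.
\end{pro}

Fix a Garside lattice $L$. The group $G$ acts freely on the vertices of the graph $X=L/\<z\>$, with finitely many orbits. In particular it is quasi-isometric to $X$.

\subsection{Narrow segments}
For a geodesic segment $Y=(\gamma_0,\dots,\gamma_\Lambda)$ in $X$, put $\tau_Y(x)=\<x,\gamma_0,\gamma_\Lambda\>$. This is a $1$-Lipschitz map to $\{0,\dots,\Lambda\}$, and $\tau_Y(\gamma_t)=t$. Put $\pi_Y(x)=\gamma_{\tau_Y(x)}$. We write $\delta_Y(A)$ for the diameter of $\tau_Y(A)$, and $\delta_Y(A,B)$ for $\delta_Y(A\cup B)$. The subscript is dropped when $Y$ is clear.

We call $Y$ \emph{$\eps$-narrow} if $\<x,\gamma_t,y\>\leq\eps$ whenever $\delta(x,y)\geq\eps$ and $t$ lies in the closed interval with endpoints $\tau(x),\tau(y)$.

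The next lemma is a variant of the fact that Morse geodesics are strongly contracting in Garside groups \cite{CW21} and in injective spaces \cite{SZ}. Its first step is a form of the recurrence property of Morse geodesics from \cite{DMS10}.

\begin{lem}\label{lem:narrow}
Let $M$ be an integer. Suppose that every $(3,0)$-quasi-geodesic path joining the endpoints of $Y$ passes within $M$ of each vertex of $Y$. Then $Y$ is $6k$-narrow, where $k=2M+1$.
\end{lem}

\begin{proof}
Let $\{u,v\}=\{\gamma_0,\gamma_\Lambda\}$ and $o=\gamma_t$. We claim that for all $x,y$,
\begin{equation}\label{eq:zigzag}
\min\{\<x,o,u\>,\ \<x,o,y\>,\ \<v,o,y\>\}<k.
\end{equation}
Otherwise Lemma~\ref{lem:median} gives a path $p$ through $u,u^k,x_k,y^k,v_k,v$, in this order. It stays at distance at least $k$ from $o$, and has length at most $(\Lambda-2k)+3k$. Give weight $1$ to the edges of $p$ and weight $3$ to all other edges of $X$. Let $q$ be a path of least weight from $u$ to $v$. Then $q$ is a $(3,0)$-quasi-geodesic. It has length at least $\Lambda$ and weight at most $\Lambda+k$, so at most $k/2$ of its edges are outside $p$. Hence $q$ stays at distance at least $k/2>M$ from $o$, a contradiction.

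Now put $\tau^*(y)=\<\gamma_\Lambda,\gamma_0,y\>$. By \eqref{eq:sym}, $o$ is between the endpoints of $Y$ in both orders. Therefore
\[\<x,o,\gamma_0\>-\<x,o,\gamma_\Lambda\>=t-\tau(x),\qquad \<\gamma_0,o,y\>-\<\gamma_\Lambda,o,y\>=t-\tau^*(y).\]
So \eqref{eq:zigzag} shows that $\<x,\gamma_t,y\><k$ if $t$ separates $\tau(x)$ from $\tau^*(y)$ and is at distance at least $k$ from both. Since $\<x,\gamma_t,x\>=\rho(x,\gamma_t)\geq|\tau(x)-t|$, taking $y=x$ gives $|\tau(x)-\tau^*(x)|<2k$.

Thus $\<x,\gamma_t,y\><k$ if $t$ separates $\tau(x)$ from $\tau(y)$ and is at distance at least $3k$ from both. If $\delta(x,y)\geq6k$, every integer between $\tau(x)$ and $\tau(y)$ is within $3k$ of such a $t$. The lemma follows.
\end{proof}

\begin{lem}\label{lem:family}
Let $o\in X$. There are an integer $\eps\geq3$, elements $w_1,w_2,w_3\in G$ and geodesics $Z_i$ from $o$ to $w_io$ such that:
\begin{enumerate}
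\item each $Z_i$ is $\eps$-narrow and has length at least $6000\eps$;
\item $\delta_{Z_i}(gZ_j)\leq\eps$ whenever $(g,j)\neq(e,i)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F=\<a,b\>$ and $w_i=\prod_{r=1}^N ab^{iN+r}$. In this proof, ``bounded'' means bounded independently of $N$, and $[e,w_i]$ is a segment in the Cayley tree of $F$. These segments have length at least $N^2$. A subword $ab^ra$ occurs at most once among the three words. So two distinct translates of the segments overlap in length at most $8N+1$.

Since $F$ is Morse, it is undistorted. A quasi-geodesic from $o$ to $w_io$ stays near $Fo$, so it is close to a quasi-geodesic of the tree. Its Hausdorff distance from $[e,w_i]o$ is therefore bounded in terms of its constants. By Lemma~\ref{lem:narrow}, any geodesics $Z_i$ are $\eps_0$-narrow with $\eps_0$ bounded. Their lengths grow at least quadratically in $N$. It thus suffices to show that $\delta_{Z_i}(gZ_j)=O(N)$, uniformly in $(g,j)\neq(e,i)$.

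Let $x_1,x_2\in gZ_j$ satisfy $\delta_{Z_i}(x_1,x_2)\geq\eps_0$. By narrowness and \eqref{eq:sym}, each $\pi_{Z_i}(x_r)$ lies on a $(1,2\eps_0)$-quasi-geodesic joining the endpoints of $gZ_j$. So there are $u_r\in[e,w_i]$ and $v_r\in[e,w_j]$ such that $u_ro$ and $gv_ro$ are at bounded distance from $\pi_{Z_i}(x_r)$. We must show that $u=u_1^{-1}u_2$ has length $O(N)$.

If $g\in F$, then $[e,w_i]$ and $g[e,w_j]$ overlap in length at least $|u|$ minus a bounded amount, and we are done. If $g\notin F$, the elements $g_r=u_r^{-1}gv_r$ lie in a fixed finite subset of $G\setminus F$, and $g_1^{-1}ug_2\in F$. By malnormality, for given $g_1,g_2$ at most one $u\in F$ has this property. So $|u|$ is bounded.
\end{proof}

Fix these data, and let $\YY$ be the family of all translates of $Z_1,Z_2,Z_3$. The group $G$ acts freely on $\YY$, and each ball meets finitely many members of $\YY$.

We have an inequality of Behrstock type \cite{Beh06,BBF15}. For distinct $Y,Y'\in\YY$ and $x\in X$,
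\begin{equation}\label{eq:behr}
\min\{\delta_Y(x,Y'),\ \delta_{Y'}(x,Y)\}\leq3\eps.
\end{equation}
Indeed, let $p=\pi_Y(x)$ and $p'=\pi_{Y'}(x)$, and say $\rho(x,p')\leq\rho(x,p)$. If $\delta_Y(x,p')>2\eps$, then narrowness and \eqref{eq:sym} give $\rho(x,p')\geq\rho(x,p)+\rho(p,p')-2\eps>\rho(x,p)$. So $\delta_Y(x,p')\leq2\eps$, and Lemma~\ref{lem:family}(2) gives \eqref{eq:behr}.

\subsection{Shortcuts}
Put $\ell=100\eps$. For each $Y=(\gamma_0,\dots,\gamma_\Lambda)\in\YY$ we make the following choices, $G$-equivariantly. Note that $\Lambda\geq60\ell$.

Choose vertices of $Y$, called \emph{ports}, which include both endpoints and have consecutive gaps in $[\ell,2\ell]$. Divide them into three \emph{zones}, given by
\[\tau<\Lambda/3,\qquad \Lambda/3\leq\tau\leq2\Lambda/3,\qquad \tau>2\Lambda/3.\]
The \emph{hubs} of these zones are, respectively, $\alpha=\gamma_0$, some port $\mu$ of the middle zone, and $\omega=\gamma_\Lambda$. Form a directed graph on the ports, with the following edges:
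\begin{itemize}
\item an edge of cost $0$ from each hub to each other port of its zone, and an edge of cost $1$ in the opposite direction;
\item edges $\alpha\to\omega$ and $\omega\to\mu$ of cost $0$, and an edge $\mu\to\alpha$ of cost $1$.
\end{itemize}
Let $\kappa(p,q)$ be the least cost of a directed path from $p$ to $q$. Then
\begin{equation}\label{eq:kappa}
\kappa(p,p)=0,\qquad|\kappa|\leq2,\qquad\kappa(p,r)\leq\kappa(p,q)+\kappa(q,r).
\end{equation}

Lift $Y$ to $L$ so that $d(\gamma_0,\gamma_t)=\lfloor t/2\rfloor$. This lift is unique up to a power of $z$, and from now on vertices of $Y$ are taken in such a lift. Since $d$ is additive along $Y$ in both directions, $d(\gamma_s,\gamma_t)$ is within $1/2$ of $|s-t|/2$. In particular, $d\geq\kappa$ on pairs of ports.

Put $\eta(x,y)=d(x,\pi x)+d(\pi y,y)$. For $p\in Y$ we have $\<x,\pi x,p\>\leq\eps$ and $\<p,\pi y,y\>\leq\eps$. This follows from narrowness, or from the Lipschitz property if $p$ is within $\eps$ of the projection. Hence, for all $x,y\in L$ and all ports $p,q$,
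\begin{gather}
\Big|\,d(x,p)+\kappa(p,q)+d(q,y)-\eta(x,y)-\tfrac12\big(\delta(x,p)+\delta(q,y)\big)\Big|\leq3\eps,\label{eq:jump}\\
d(x,y)\leq\eta(x,y)+\tfrac12\delta(x,y)+3\eps,\label{eq:upper}\\
d(x,y)\geq\eta(x,y)+\tfrac12\delta(x,y)-3\eps\qquad\text{if }\delta(x,y)\geq\eps.\label{eq:lower}
\end{gather}

A \emph{route} from $x$ to $y$ is a sequence of $n\geq0$ \emph{jumps} $(Y_r,p_r,q_r)$, where $p_r,q_r$ are ports of $Y_r\in\YY$. With $q_0=x$ and $p_{n+1}=y$, its \emph{cost} is
\[\sum_{r=0}^n d(q_r,p_{r+1})+\sum_{r=1}^n\kappa(p_r,q_r).\]
The cost does not depend on the lifts of the $Y_r$. A route is \emph{reduced} if all routes from $x$ to $y$ with fewer jumps cost strictly more. Every route can be replaced by a reduced route of no greater cost.

\begin{lem}\label{lem:reduced}
In a reduced route the $Y_r$ are pairwise distinct. For each $r$ we have $p_r\neq q_r$ and
\[\delta_{Y_r}(x,q_{r-1})\leq3\eps,\qquad\delta_{Y_r}(y,p_{r+1})\leq3\eps,\qquad\delta_{Y_r}(x,y)\geq38\eps.\]
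This remains true for any real cost functions $\kappa$ satisfying \eqref{eq:kappa}.
\end{lem}

\begin{proof}
Since $d\geq\kappa$ on ports, two consecutive jumps in the same segment could be merged. So $Y_r\neq Y_{r+1}$. No jump can be deleted, so
\[d(q_{r-1},p_r)+\kappa(p_r,q_r)+d(q_r,p_{r+1})<d(q_{r-1},p_{r+1}).\]
Thus $p_r\neq q_r$. Writing $\delta=\delta_{Y_r}$, we get from \eqref{eq:jump} and \eqref{eq:upper} that
\[\delta(q_{r-1},p_r)+\delta(q_r,p_{r+1})\leq\delta(q_{r-1},p_{r+1})+12\eps.\]
Hence $\ell\leq\delta(p_r,q_r)\leq2\delta(q_{r-1},p_{r+1})+12\eps$, and so $\delta(q_{r-1},p_{r+1})\geq44\eps$.

Put $Y_0=\{x\}$ and let $w\in Y_i$. We show by induction that $\delta_{Y_r}(w,Y_{r-1})\leq3\eps$ for $i<r\leq n$. For $r=i+1$ this follows from Lemma~\ref{lem:family}(2), or is trivial if $i=0$. If it holds for some $r<n$, then $\delta_{Y_r}(w,Y_{r+1})\geq41\eps$, and \eqref{eq:behr} gives it for $r+1$.

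As $\delta_{Y_r}(Y_r)>6\eps$, it follows that $Y_i\neq Y_r$. Taking $w=x$ gives the first inequality. The second is symmetric, and the third follows from them.
\end{proof}

If $\delta_Y(x,y)\geq\eps$, then $\rho(x,\pi_Yx)\leq\rho(x,y)+2\eps$. So there are finitely many reduced routes from $x$ to $y$. Let $d'(x,y)\in\Z$ be the least cost of a route, and put $\rho'(x,y)=d'(x,y)+d'(y,x)$.

The function $d'$ is $H$-invariant and satisfies the triangle inequality. We have $d'\leq d$ and $d'(x+i,y+j)=d'(x,y)+i-j$. A reduced route from $x$ to $x$ has no jumps, so $d'(x,x)=0$.

\begin{lem}\label{lem:newposet}
Let $P$ be the set $L$ with the relation $d'(x,y)\leq0$. Then $P$ is a coarse lattice for $(H,z)$, with associated functions $d'$ and $\rho'$.
\end{lem}

\begin{proof}
Let $\Lambda_0$ be the largest length of the $Z_i$. In the directed graph on the ports, each simple cycle has cost $1$ and at most three edges, and each simple path has at most four edges. Lower the cost of every edge by $1/4$. The resulting function $\kappa^-$ still satisfies \eqref{eq:kappa}, and $\kappa^-(p,q)\leq\kappa(p,q)-1/4$ for $p\neq q$. By Lemma~\ref{lem:reduced}, every route from $x$ to $x$ has nonnegative cost for $\kappa^-$.

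Take reduced routes of least $\kappa$-cost from $x$ to $y$ and from $y$ to $x$, and concatenate them. By the previous paragraph, they have at most $4\rho'(x,y)$ jumps in total. Each jump saves at most $\Lambda_0$, so
\[\rho'\leq\rho\leq(1+4\Lambda_0)\rho'.\]
Hence the relation is antisymmetric and has finite intervals. So $P$ is an $(H,z)$-poset.

We apply Lemma~\ref{lem:transfer} to $P$, with $\rho_0=\rho$ and with $I(x,y)$ the set of points between $x$ and $y$ for $d$. Conditions (2) and (3) follow from Lemma~\ref{lem:median}(3), which also shows that $\rho(o,I(x,y))=\<x,o,y\>$.

To check (1), let $m\in I(x,y)$, and take a reduced route of least cost from $x$ to $y$. Put $C=\eps+\Lambda_0$. For $1\leq r\leq n$, one of $\delta_{Y_r}(x,m)$ and $\delta_{Y_r}(m,y)$ is at least $\eps$. By narrowness,
\[\<x,q_r,m\>\leq C\qquad\text{or}\qquad\<m,p_r,y\>\leq C.\]
The first inequality also holds for $r=0$, and the second for $r=n+1$. So there is $r$ such that the first holds for $r$ and the second for $r+1$. Then
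\begin{align*}
d(x,y)&=d(x,m)+d(m,y)\\
&\geq d(x,q_r)+d(q_r,m)+d(m,p_{r+1})+d(p_{r+1},y)-2C\\
&\geq d(x,y)+\<q_r,m,p_{r+1}\>-2C.
\end{align*}
So some $m'\in I(q_r,p_{r+1})$ satisfies $\rho'(m,m')\leq\rho(m,m')\leq2C$. Splitting the route at $m'$ shows that $m'$ is between $x$ and $y$ for $d'$.
\end{proof}

\begin{lem}\label{lem:forced}
Let $Y\in\YY$ and $\delta_Y(x,y)\geq3\ell$. Then there are ports $p,q$ of $Y$, with $\delta_Y(x,p)\leq2\ell$ and $\delta_Y(y,q)\leq2\ell$, such that the hubs of their zones are both between $x$ and $y$ for $d'$.
\end{lem}

\begin{proof}
Take a reduced route of least cost from $x$ to $y$. Suppose that $Y$ is none of the $Y_r$. By Lemma~\ref{lem:reduced} and \eqref{eq:behr}, each $r$ satisfies $\delta_Y(x,Y_r)\leq3\eps$ or $\delta_Y(y,Y_r)\leq3\eps$. So $\delta_Y(q_r,p_{r+1})\geq3\ell-6\eps$ for some $0\leq r\leq n$. Insert there a jump in $Y$, between ports within $\ell$ of $\pi_Y(q_r)$ and $\pi_Y(p_{r+1})$. By \eqref{eq:jump} and \eqref{eq:lower}, the cost drops by at least $\ell/2-9\eps>0$, a contradiction.

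So $Y=Y_r$ for some $r$. Put $p=p_r$ and $q=q_r$. Replacing $p$ by a port within $\ell$ of $\pi_Y(q_{r-1})$ cannot lower the cost. So \eqref{eq:jump} gives $\delta_Y(q_{r-1},p)\leq\ell+12\eps$, and then $\delta_Y(x,p)\leq\ell+15\eps\leq2\ell$. The estimate for $q$ is the same.

Since $p\neq q$, every directed path from $p$ to $q$ visits the hubs of both zones. For either hub $v$ we therefore have $\kappa(p,q)=\kappa(p,v)+\kappa(v,q)$, and we can split the route at $v$.
\end{proof}

\subsection{The seed}

\begin{proof}[Proof of Proposition~\ref{pro:seed}]
The group $H$ is torsion-free, so $\widehat P$ is a Garside lattice by Lemma~\ref{lem:newposet} and Theorem~\ref{thm:completion}. In this proof the order, the links and the word ``between'' refer to $\widehat P$.

The hubs of each $Y\in\YY$ satisfy $\alpha<\omega<\mu<\alpha+1$. Lift $Z_1,Z_2,Z_3$ so that they start at the same point $o\in P$. They end at points $h_io$, where $h_i\in H$ lifts $w_i$. We show that these data form a seed.

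\emph{The hub $\omega$ covers $\alpha$.} Suppose that $\alpha<\xi<\omega$. Then there are $x,y\in P$ with $x\leq\xi\leq y$, $x\not\leq\alpha$ and $\omega\not\leq y$. Using $\alpha<\omega<\mu<\alpha+1$, we find
\begin{gather*}
d'(x,\alpha)=1,\qquad d'(x,\omega)=d'(x,\mu)=0,\\
d'(\alpha,y)=0,\qquad d'(\omega,y)=d'(\mu,y)=1.
\end{gather*}
So neither $\alpha$ nor $\mu$ is between $x$ and $\omega$. By Lemma~\ref{lem:forced}, $\tau(x)\geq2\Lambda/3-2\ell$. Likewise neither $\mu$ nor $\omega$ is between $\alpha$ and $y$, so $\tau(y)\leq\Lambda/3+2\ell$. Thus $\delta(x,y)\geq3\ell$, and some hub $v$ is between $x$ and $y$. But then $d'(x,y)=d'(x,v)+d'(v,y)=1$, which contradicts $x\leq y$.

\emph{The six points are far apart.} They lift the endpoints other than $o$ of the six distinct segments $Z_i$ and $w_i^{-1}Z_i$. Let $v,v'$ be two of them, and let $Y$ be the segment corresponding to $v$. For $x\in P$ put $\lambda(x)=\delta_Y(o,x)$. Then $\lambda(v)=\Lambda$ and $\lambda(v')\leq\eps$.

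Call $x,y\in P$ \emph{related} if $o$ fails to be between them in at least one of the two orders. Since $o$ is an endpoint of $Y$, Lemma~\ref{lem:forced} shows that
\begin{equation}\label{eq:related}
\text{if $x,y$ are related and }\lambda(x)<\Lambda/3-2\ell,\text{ then }\lambda(y)<\lambda(x)+3\ell.
\end{equation}

Suppose that $v'=\xi_0,\xi_1,\xi_2,\xi_3=v$ are vertices of $\Lk(o)$, with consecutive terms comparable or equal. Choose $x_i,y_i\in P$ such that $x_i\leq\xi_i\leq y_i$, $x_i\not\leq o$ and $o+1\not\leq y_i$. We take $x_0=v'$ and $x_3=v$. If $\xi_i\leq\xi_j$, then $d'(x_i,o)\geq1$, $d'(o,y_j)\geq0$ and $d'(x_i,y_j)\leq0$, so $x_i$ and $y_j$ are related. Hence $x_i$ and $x_{i+1}$ are both related to $y_j$, where $\xi_j$ is the larger of $\xi_i$ and $\xi_{i+1}$.

We thus pass from $v'$ to $v$ in six steps between related points. Since $\eps+15\ell<\Lambda/3-2\ell$, we may apply \eqref{eq:related} at every step. This gives $\Lambda\leq\eps+18\ell$, a contradiction.
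\end{proof}

\begin{thm}\label{thm:main}
Let $H$ be torsion-free, and let $z\neq e$ be central with $H/\<z\>$ acylindrically hyperbolic. The following are equivalent: \emph{(1)} $H$ is Garside with Garside element $z$; \emph{(2)} $H$ is weak Garside; \emph{(3)} there is a coarse lattice for $(H,z)$.
\end{thm}

\begin{proof}
If (1) holds, then $H$ with its prefix order is a Garside lattice, and Lemma~\ref{lem:median} gives (3). Theorem~\ref{thm:completion} shows that (3) implies (2).

Assume (2), and let $L$ be a Garside lattice for some pair $(H,z')$. By Lemma~\ref{lem:median}(1), $H$ is finitely generated. Let $K$ be the maximal finite normal subgroup of $H/\<z\>$. Its preimage in $H$ is torsion-free and virtually cyclic. So it equals $\<z_0\>$, where $z$ is a positive power of $z_0$. This subgroup is normal and $z$ is central, so $z_0$ is central.

The center of $H/\<z\>$ is finite, so $z'=z_0^m$ for some $m\neq0$. After reversing the order of $L$ if necessary, we may assume that $m>0$. The set $L_0=\{x\in L: x\leq z_0x\}$ is an $H$-invariant sublattice. It is nonempty, because it contains $x\wedge z_0x\wedge\dots\wedge z_0^{m-1}x$ for every $x\in L$. So $L_0$ is a Garside lattice for $(H,z_0)$.

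By (AH1) and Propositions~\ref{pro:seed} and \ref{pro:one}, $H$ is Garside with Garside element $z_0$. Then $z$ is also a Garside element.
\end{proof}

\section{Application to hyperbolic groups}\label{sec:hyp}

\begin{thm}\label{thm:hyp}
Every torsion-free central extension $H$ of a non-elementary hyperbolic group $G$ by $\Z=\<z\>$ is Garside, with Garside element $z$. For any hyperbolic group $G$, the product $G\times\Z$ is Garside if and only if $G$ is torsion-free.
\end{thm}

\begin{proof}
Garside groups are torsion-free, and a torsion-free elementary hyperbolic group is trivial or infinite cyclic. So the second assertion follows from the first. For the first, we order $H$ by means of weighted words, a device due to Neumann and Reeves \cite{NR97}.

Let $T\subset H$ be a finite symmetric set whose image generates $G$, and let $\rho_0$ be the associated word metric on $G$. By the linear isoperimetric inequality, there is an integer $C\geq1$ such that $t_1\cdots t_n=z^j$, with $t_i\in T$, implies $|j|\leq Cn$. For $x,y\in H$ put
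\[d(x,y)=\min\{2Cn+j\ :\ xt_1\cdots t_n=yz^j,\ t_i\in T\}.\]
Two expressions for the same pair $x,y$, with data $(n,j)$ and $(n',j')$, satisfy $|j-j'|\leq C(n+n')$. So the minimum exists, and an optimal word has length $n\leq3\rho_0(x,y)$.

The function $d$ satisfies the triangle inequality, $d(x,x)=0$, and $d(x,y)+d(y,x)\geq2C\rho_0(x,y)$. So the relation $d(x,y)\leq0$ makes $H$ an $(H,z)$-poset, with associated function $d$ and with $X=G$. Subwords of optimal words are optimal. Hence an optimal word traces a $(3,0)$-quasi-geodesic in the Cayley graph of $G$, all of whose vertices are between $x$ and $y$.

Choose $\delta\geq1$ such that geodesic triangles in the Cayley graph are $\delta$-thin. Let $I(x,y)$ be the set of vertices within $2\delta$ of some geodesic from $x$ to $y$. We check the conditions of Lemma~\ref{lem:transfer}. Condition (1) follows from the Morse lemma.

For (2), take the vertex of a geodesic $[o,x]$ at distance $\lfloor(x|y)_o\rfloor$ from $o$, where $(x|y)_o$ is the Gromov product. This also shows that $\rho_0(o,I(x,y))\leq(x|y)_o$.

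In (3) we therefore have $(a|b)_o\geq k$ on $A\times B$. Pick $a_0\in A$, and let $m$ be the vertex of $[o,a_0]$ at distance $k$ from $o$. It is within $\delta$ of the corresponding vertex of each $[o,b]$, and hence within $2\delta$ of each $[o,a]$.

So $H$ is a coarse lattice, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Application to Artin groups and complex braid groups}\label{sec:artin}

\subsection{Spherical and Euclidean Artin groups}
Irreducible Euclidean Artin groups are acylindrically hyperbolic \cite{Cal22}. An irreducible spherical Artin group of rank at least two is Garside and has infinite cyclic center, and the quotient by the center is acylindrically hyperbolic \cite{CW17}.

\begin{thm}\label{thm:artin}
If $G$ has finite index in an Artin group $A$ of type $\widetilde A_n$, $\widetilde B_n$ or $\widetilde C_n$, then $G\times\Z$ is Garside. Every finite index subgroup of an irreducible spherical Artin group is Garside.
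\end{thm}

\begin{proof}
Being weak Garside and being acylindrically hyperbolic both pass to finite index subgroups. So the second assertion follows from Theorem~\ref{thm:main}, the case of rank one being trivial. For the first, it suffices to show that $A\times\Z$ is weak Garside. In type $\widetilde A_n$ this is proved in \cite{HH25}. In the other two types we use the change of variables of Callegaro, Moroni and Salvetti \cite[Section~3]{CMS10}, see also \cite{Oko79}.

Let $\Omega\subset\C^n$ be defined by $x_j\pm x_k\notin\Z$ for $j\neq k$, together with $x_j\notin\Z$ in type $\widetilde B_n$, or $2x_j\notin\Z$ in type $\widetilde C_n$. Let $W_0$ be the group of signed permutations. The affine Weyl group $W$ has index at most $2$ in $\Z^n\rtimes W_0$. It acts freely on $\Omega$, and $A=\pi_1(\Omega/W)$ \cite{vdL83}. Consider the map
\[(x,t)\mapsto e^{2\pi it}\Big(1,\frac{1+e^{2\pi ix_1}}{1-e^{2\pi ix_1}},\dots,\frac{1+e^{2\pi ix_n}}{1-e^{2\pi ix_n}}\Big).\]
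It identifies $(\Omega\times\C)/\Z^{n+1}$, $W_0$-equivariantly, with the complement $M$ of a complexified real arrangement in $\C^{n+1}$. In type $\widetilde C_n$ this is the reflection arrangement $B_{n+1}$. In type $\widetilde B_n$ it is the arrangement $D_{n+1}$ together with the first coordinate hyperplane. Both arrangements are simplicial \cite[Section~3]{CMS10}.

By Deligne \cite{Del72}, the universal cover $\widetilde M$ is contractible. Moreover, the lifts of the real chambers, ordered by positive galleries, form a Garside lattice $L$ for $(\pi_1M,z)$, where $z$ is the class of an orbit of the scalar circle action.

Let $\widetilde W_0$ be the group of all lifts of elements of $W_0$ to $\widetilde M$. Since $W_0$ acts by real linear maps, $\widetilde W_0$ acts on $L$ by automorphisms. It contains $\pi_1M$ with finite index, so it has finite stabilizers and finitely many orbits. The group
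\[A\times\Z=\pi_1\big((\Omega\times\C)/(W\times\Z)\big)\]
has index at most $2$ in $\widetilde W_0$ and contains $z$. It acts freely on the contractible manifold $\widetilde M$, so it is torsion-free. Hence it acts freely on $L$, and it is weak Garside.
\end{proof}

\subsection{Complex braid groups}
To treat $B(G_{31})$ we need a strongly contracting element. Let $L$ be the lattice of a connected Garside groupoid, with vertex group $H$. In this subsection $x+1$ denotes $x\Delta$. Some power of this automorphism of $L$ is a central element $z\in H$. We define $d$, $\rho$ and $X$ as in Section~\ref{sub:posets}, using this automorphism. The formulas of that section and Lemma~\ref{lem:median} hold with the same proofs, and $H/\<z\>$ acts properly on the graph $X$.

Two elements of a bounded lattice are \emph{complements} if their meet is the minimum and their join is the maximum. The next lemma is modeled on the elements constructed by Calvez and Wiest \cite{CW17} in spherical Artin groups.

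\begin{lem}\label{lem:contracting}
Let $(\gamma_t)_{t\in\Z}$ satisfy $\gamma_t<\gamma_{t+1}<\gamma_t+1$ and $h\gamma_t=\gamma_{t+p}$, for some $h\in H$ and $p\geq1$. Assume that:
\begin{itemize}
\item for all $t$, the elements $\gamma_{t-1}+1$ and $\gamma_{t+1}$ are complements in $[\gamma_t,\gamma_t+1]$;
\item for some $a$ and $b$, $\gamma_{a+1}$ covers $\gamma_a$, and $\gamma_b+1$ covers $\gamma_{b+1}$.
\end{itemize}
Then $\gamma$ is a strongly contracting geodesic in $X$.
\end{lem}

\begin{proof}
The increments of $t\mapsto d(x,\gamma_t)$ are $-1$ or $0$. An increment $0$ is never followed by $-1$. Otherwise, after translating $x$, we would have $x\leq\gamma_{t-1}+1$, $x\leq\gamma_{t+1}$ and $x\not\leq\gamma_t$. Dually, the increments of $t\mapsto d(\gamma_t,x)$ are $0$ or $1$, and $1$ is never followed by $0$.

Taking $x=\gamma_s$ gives $d(\gamma_s,\gamma_t)=\max(s-t,0)$, so $\gamma$ is a geodesic. For any $x$, comparison with $\gamma_0$ shows that there are integers $\tau(x),\tau^*(x)$ such that, up to additive constants,
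\[d(x,\gamma_t)=\max(\tau(x)-t,0),\qquad d(\gamma_t,x)=\max(t-\tau^*(x),0).\]
Let $J(x)$ be the interval with endpoints $\tau(x),\tau^*(x)$. Then $\rho(x,\gamma_t)$ is minimal exactly on $J(x)$, and grows with slope one outside it.

Suppose that $\tau^*(y)\leq a<\tau(x)$. Translate $x,y$ so that $d(x,\gamma_a)=1$ and $d(\gamma_a,y)=0$. Then $x\vee\gamma_a=\gamma_{a+1}\not\leq y$. So $x\not\leq y$, which means that $\<x,\gamma_a,y\>=0$.

Suppose that $\tau(x)\leq b<\tau^*(y)$. Translate $x,y$ so that $d(x,\gamma_b)=1$ and $d(\gamma_b,y)=0$. Then $\gamma_{b+1}\leq y$ and $x\vee\gamma_{b+1}=\gamma_b+1\not\leq y$. So again $x\not\leq y$, and $\<x,\gamma_b,y\>=0$.

We may shift $a$ and $b$ by multiples of $p$. Neither situation can occur with $y=x$, since $x$ would then lie on $\gamma$, where $\tau=\tau^*$. Hence $J(x)$ has length less than $p$.

Now let $s=\max J(x)$ and suppose that $\min J(y)\geq s+3p$. Choose $a,b\in[s+p,s+2p)$. Then $\<y,\gamma_a,x\>=0$ and $\<x,\gamma_a,y\>\leq|a-b|<p$. Both $\rho(x,\gamma_a)$ and $\rho(\gamma_a,y)$ are at least $p$. By \eqref{eq:sym}, $\rho(x,y)$ exceeds both of them. So a ball disjoint from $\gamma$ projects to a set of diameter at most $9p$.
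\end{proof}

We recall the groupoid of $B(G_{31})$ from \cite[Section~11]{Bes15}, see also \cite{Gar23,GarS}. Let $c$ be a Coxeter element of the Weyl group of type $E_8$, endowed with the prefix order for reflection length. Then $B(G_{31})$ is a vertex group of a connected Garside groupoid with $88$ objects. The objects are the elements $u\leq c$ of reflection length $4$ such that $u\,c^{-8}uc^8=c$.

The simple morphisms with source $u$ form a lattice isomorphic to $[e,u]$. This is the noncrossing partition lattice of a simply laced root subsystem $\Phi_u$ of rank $4$. The Kreweras map $K(x)=x^{-1}u$ is an order-reversing bijection of $[e,u]$, and $K(x)$ is a complement of $x$.

\begin{pro}\label{pro:G31}
For $H=B(G_{31})$, the group $H/\<z\>$ is acylindrically hyperbolic.
\end{pro}

\begin{proof}
Call a simple morphism \emph{proper} if it is neither an identity nor $\Delta$, and define $\partial s$ by $s\,\partial s=\Delta$. Let $\Gamma$ be the finite directed graph on the proper simple morphisms, with an arrow $s\to t$ when $t$ is a complement of $\partial s$. A closed directed path through an atom and a coatom lifts to a sequence as in Lemma~\ref{lem:contracting}. We show that such a path exists.

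Let $\nu(x)$ be the number of complements of $x$, so that $\nu(Kx)=\nu(x)$. Let $N$ be the maximum of $\nu$. Give an arrow $s\to t$ the weight $1+N-\nu(t)$ if $t=K(\partial s)$, and the weight $1$ otherwise. The map $\partial$ is a bijection from the proper simple morphisms with target $u$ to those with source $u$. So at each vertex the incoming weights and the outgoing weights both sum to $N$. It follows that each connected component of $\Gamma$ is strongly connected. Note also that two elements with a common complement lie in the same component.

The element $c^6$ has order $5$ and permutes the $88$ objects by conjugation. So it fixes some object $u$. It has no nonzero fixed vector, because the exponents of $E_8$ are prime to $5$. Hence it induces an automorphism of order $5$ of $\Phi_u$. Among the simply laced root systems of rank $4$, only $A_4$ has such an automorphism.

So $[e,u]$ is the lattice of noncrossing partitions of $\{1,\dots,5\}$. Omitting singletons, consecutive terms of the sequence
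\[13,\qquad245,\qquad12|34,\qquad23|45,\qquad34|125\]
are complements. So the atom $13$ and the coatom $34|125$ lie in the same component of $\Gamma$, which gives the required path.

Finally, $H$ contains the four-strand braid group \cite{Gar24}, so $H/\<z\>$ is not virtually cyclic. We conclude by Lemma~\ref{lem:contracting} and (AH2).
\end{proof}

\begin{thm}\label{thm:complex}
The braid group $B(W)$ of every finite complex reflection group $W$ is Garside.
\end{thm}

\begin{proof}
Taking direct products, we may assume that $W$ is irreducible. If $W$ is well-generated, the result is due to Bessis \cite{Bes15}. Otherwise the Shephard--Todd classification leaves three cases.

If $W=G(de,e,n)$ with $d,e,n\geq2$, then $B(W)$ has index $e$ in the spherical Artin group of type $B_n$ \cite{BMR98}. So Theorem~\ref{thm:artin} applies.

If $W$ has rank two, the hyperplane complement is the product of $\C^*$ with a sphere having at least three punctures. So $B(W)$ is a torsion-free central extension of a non-elementary virtually free group by $\Z$. Theorem~\ref{thm:hyp} applies.

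If $W=G_{31}$, then $B(W)$ is weak Garside. We conclude by Proposition~\ref{pro:G31} and Theorem~\ref{thm:main}.
\end{proof}

\end{document}
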